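# Token swapping and weighted transposition distances: the factors 4 and 2 are optimal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Farnoud, Milenkovic and Touri approximate the weighted transposition distance between rankings within a factor 4, and within a factor 2 for metric weights. For metric weights they also give a 2-approximation for rank aggregation. We prove that all three factors are optimal unless P = NP. In particular, token swapping is NP-hard to approximate within $4-\varepsilon$, even on graphs of maximum degree three. The best previous hardness factor was $14/13-\varepsilon$. We also show that the $(2+2W)$-approximation for tokens with weights in $[1,W]$ is optimal. Finally, for every fixed number $s\ge3$ of votes, the ratio $2-2/s$ obtained by returning a random vote cannot be improved unless NP = RP.

## 1. Introduction

Give each transposition $(x\,y)$ a nonnegative weight. The *weighted transposition distance* between two permutations is the least total weight of a sequence of transpositions turning one into the other [1, 2]. It was proposed in [1] for aggregating rankings when some candidates are more similar than others.

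We use two special cases. Let $G$ be a connected graph with one token on each vertex. A *configuration* is a bijection from tokens to vertices. For rankings, the vertices are the candidates and the tokens are the ranks. A *swap* exchanges the tokens at the ends of an edge. For configurations $\alpha,\beta$, define:

- $d(\alpha,\beta)$, the least number of swaps turning $\alpha$ into $\beta$. Computing it is the *token swapping* problem [3]. It is the case of weight 1 on edges and prohibitive weight elsewhere.
- $\bar d(\alpha,\beta)$, the weighted transposition distance for the metric weights $\operatorname{dist}_G(x,y)$.
- $D(\alpha,\beta)=\sum_c\operatorname{dist}_G(\alpha(c),\beta(c))$, the total displacement of the tokens.

The following bounds are known [1, 2, 4]:

$$\tfrac12D\ \le\ \bar d\ \le\ d\ \le\ 2\bar d\ \le\ 2D.\tag{1}$$

Indeed, a transposition at distance $t$ changes $D$ by at most $2t$, and it can be carried out by $2t-1$ swaps. Also, a cycle $(x_1\,\dots\,x_n)$ is a product of the transpositions $(x_i\,x_{i+1})$, whose weights are distinct terms of $D$.

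### Previous results

The bounds in (1) extend to arbitrary weights. They give a 4-approximation for the distance in general and a 2-approximation for metric weights [1, 2]. Miltzow et al. [4] gave a 4-approximation for token swapping and its colored version, and proved APX-hardness. Hiken and Wein [5] raised the hardness factor to $14/13-\varepsilon$, and showed that a restricted class of algorithms cannot beat 4.

Suppose instead that tokens have weights in $[1,W]$ and that a swap costs the sum of its two token weights. Wein and Zhang [6] gave a $(2+2W)$-approximation, again with a matching barrier for a restricted class of algorithms.

*Rank aggregation* asks for a configuration minimizing the sum of distances to given votes $\sigma_1,\dots,\sigma_s$. The matching algorithm of [1] has ratio 2 for metric weights. In any metric space, a uniformly random vote has expected ratio at most $2-2/s$, by the triangle inequality. The factor 2 can be beaten for the Kendall distance [7] and the Ulam distance [8]. Exact aggregation is NP-hard for unit transposition weights [9]. We know of no earlier inapproximability result for computing $\bar d$.

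### New results

**Theorem 1.** For every $\varepsilon>0$, given a connected graph of maximum degree three and configurations $\alpha\ne\beta$, it is NP-hard to distinguish

$$d(\alpha,\beta)\le(\tfrac12+\varepsilon)D(\alpha,\beta)\qquad\text{from}\qquad d(\alpha,\beta)\ge(2-\varepsilon)D(\alpha,\beta).$$

Hence token swapping, colored token swapping and the weighted transposition distance are NP-hard to approximate within any constant below 4. By (1), the two cases give $\bar d\le(\frac12+\varepsilon)D$ and $\bar d\ge(1-\frac\varepsilon2)D$. So the distance for metric weights is NP-hard to approximate within any constant below 2.

**Theorem 2.** For every fixed rational $W\ge1$ and every $\varepsilon>0$, token swapping with token weights in $\{1,W\}$ is NP-hard to approximate within $2+2W-\varepsilon$, even in maximum degree three.

**Theorem 3.** Fix $s\ge3$ and $\varepsilon>0$. Unless P = NP, no polynomial-time algorithm, given a connected graph of maximum degree three and $s$ votes, always outputs a $(2-2/s-\varepsilon)$-approximate aggregate under $\bar d$. The same holds under $d$. Unless NP = RP, no randomized polynomial-time algorithm achieves this ratio in expectation.

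The algorithm in Theorem 3 only has to output a ranking, and need not evaluate any distance. So Theorem 3 does not follow directly from Theorem 1. All our reductions are deterministic.

### Idea of the proof

Consider a long path, which we call a *corridor*, whose own tokens are already at their destinations. If many tokens cross it in each direction, nearly every swap can advance two of them, so each step costs about $1/2$. If a single token crosses, it displaces the tokens in the corridor and they must be put back, so each step costs about 2.

We give each moving token one route for every label of a Label Cover vertex. A satisfying labeling sends heavy, balanced traffic through every corridor that is used. If no good labeling exists, nearly all traffic is light and one-way. High girth keeps the tokens on their routes.

Hiken and Wein [5] introduced the use of Label Cover to make tokens share paths. The cheap two-way exchange appears in an example of Wein and Zhang [6]. Random high-girth constructions that enforce canonical paths come from network design and routing [10, 11]. Our agreement tests follow the spirit of Feige's multi-prover system [12].

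## 2. Two ingredients

A *Label Cover* instance $\Phi$ consists of a simple biregular bipartite graph $(U,V,E)$, alphabets $\Sigma$ and $\Gamma$, and maps $f_e:\Sigma\to\Gamma$ for $e\in E$. A labeling $\Lambda$ sends $U$ to $\Sigma$ and $V$ to $\Gamma$. It satisfies $e=uv$ if $f_e(\Lambda(u))=\Lambda(v)$. Let $\operatorname{val}(\Phi)$ be the largest fraction of edges satisfied by a labeling.

We use the following standard consequence of the PCP theorem [13] and parallel repetition [14], applied to Feige's 3SAT-5 [12].

**Label Cover theorem.** There is an absolute constant $C$ such that, for every $\gamma\in(0,\frac12]$, it is NP-hard to distinguish $\operatorname{val}(\Phi)=1$ from $\operatorname{val}(\Phi)\le\gamma$ on instances whose degrees and alphabet sizes are at most $\gamma^{-C}$.

The second ingredient is a constant-size family of permutations.

**Lemma 4.** Let $\eta>0$, and let $Q,r,q,s,g,m$ be positive integers with $r\ge\eta^{-2}$. There exist $N$ and permutations

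$$\rho_{\kappa,i}\ \ (\kappa\in[Q],\,i\in[r]),\qquad \theta_a\ \ (a\in[q]),\qquad \nu_y\ \ (y\in[s])$$

of $[N]$ with the following properties.

**(P1)** For all $\kappa\ne\kappa'$ and all $X,X'\subseteq[N]$,
$$\sum_{i=1}^r|\rho_{\kappa,i}(X)\cap\rho_{\kappa',i}(X')|\le rN\left(\frac{|X||X'|}{N^2}+\eta\right).$$

**(P2)** Regard these permutations as distinct letters. Call $j\in[N]$ *free* if no nonempty reduced word of length at most $g$ in the letters and their inverses fixes $j$. Then all but at most $N/m$ points are free.

*Proof.* Choose the permutations independently and uniformly, and let $N\to\infty$.

For fixed $\kappa,\kappa',X,X'$, the summands in (P1) are independent hypergeometric variables with mean $|X||X'|/N$. By Hoeffding's comparison with sampling with replacement [15], each centered summand has moment generating function at most $e^{t^2N/8}$. So the inequality fails with probability at most $e^{-2\eta^2rN}\le e^{-2N}$. The union bound $Q^24^Ne^{-2N}$ tends to zero.

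For (P2), fix a word and a point $j$, and expose the trajectory of $j$ letter by letter. While the visited points are distinct, the next value has not yet been exposed, because the word is reduced. That value is uniform on at least $N-g$ points. So the trajectory repeats a point with probability at most $g^2/(N-g)$. The number of words does not depend on $N$, so the expected number of non-free points stays bounded. Markov's inequality finishes the proof. ∎

## 3. The construction

Fix the number of votes $s\ge2$. Theorems 1 and 2 use $s=2$. Let $m$ be a large constant. **Constants in $O(\cdot)$ depend only on $s$ and $W$, never on $m$ or $\Phi$.** Put

$$\ell=m^3,\qquad k=m^6,\qquad \gamma=m^{-7}.$$

Take $\Phi$ from the Label Cover theorem, with $\Sigma=[q]$. Replace each $u\in U$ by $2k$ identical copies. This preserves the value and makes the degree on $V$ at least $2k$. Put

$$\eta=\gamma/q^2,\qquad r=\eta^{-2}.$$

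**Tests.** A *test of type* $y\in[s]$ is a tuple $h=(y;e_1,\dots,e_{2k})$, where the $e_p$ are distinct edges with a common endpoint in $V$. We call $p$ a *position*, and write $u(h,p)$ for the endpoint of $e_p$ in $U$. For a fixed $h$, these $2k$ vertices are distinct.

Let $H$ be the set of all tests. By biregularity, every $u$ occurs in the same number $\omega$ of tests of each type. Put

$$R=r\omega,\qquad L=R\ell m.$$

A *round* is a pair $(h,i)\in H\times[r]$. Fix a linear order on the rounds.

Greedily give each triple $(h,p,a)\in H\times[2k]\times\Sigma$ a color $\kappa(h,p,a)\in[Q]$, where $Q=(2k+s\omega)q$. Do this so that two distinct triples get different colors whenever they have the same $h$ or the same $u(h,p)$.

Apply Lemma 4 with $g=2L+5$. All its parameters are bounded in terms of $m$ and $s$, so exhaustive search finds the permutations in constant time.

**The skeleton $G_0$.** A *demand* is a pair $c=(u,j)\in U\times[N]$. The demands will be the tokens that have to move. Call $(u,j)$ *good* if $j$ is free. Put

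$$M=|U|N,\qquad Z=MR\ell.$$

There are $M$ demands, and at most $M/m$ of them are not good. The graph $G_0$ has three kinds of parts.

1. *Sites.* There is a vertex $[u,j]$ for each $u\in U$ and $j\in[N]$. The demand $c=(u,j)$ has *centers* $z_a(c)=[u,\theta_a(j)]$ for $a\in\Sigma$, and *terminals* $t_y(c)=[u,\nu_y(j)]$ for $y\in[s]$.

2. *Corridors.* For each $(h,i,b,j')\in H\times[r]\times\Gamma\times[N]$ there is an edge on two new vertices, its left and right *ports*. Its type is the type of $h$.

3. *Routes.* For each demand $c=(u,j)$, label $a$ and type $y$, there is a path $P(c,a,y)$ from $z_a(c)$ to $t_y(c)$. It passes through one corridor for each round $(h,i)$ in which $h$ has type $y$ and contains $u$, in the order of the rounds. If $u=u(h,p)$, that corridor is
$$\bigl(h,\ i,\ f_{e_p}(a),\ \rho_{\kappa(h,p,a),i}(j)\bigr).\tag{2}$$
We say that the route uses this corridor *in position $p$*. It goes from left to right if $p\le k$, and from right to left otherwise. The center, the $R$ corridors and the terminal are linked in this order through $R+1$ new vertices of degree two. These are the route's *private vertices*.

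**The graph $G$.** Subdivide every corridor by $\ell$ *inner vertices*. Replace each site or port, of degree $n$ say, by a smallest complete binary tree with at least $n+2$ leaves, and attach its edges to distinct leaves. Call these trees *junctions*, and identify each site with the root of its junction. Finally, link the connected components in a chain by bridges between unused leaves.

The graph $G$ is connected, has maximum degree three, and is computable in polynomial time.

In $G_0$, ports have degree at most $2kq+1$ and sites have degree $2sq$. Since $q\le m^{7C}$, there is $\delta=O(\log m)$ such that any two vertices in or adjacent to one junction are at distance at most $\delta$. Call a transposition of two such vertices a *jump*. A jump takes at most $2\delta$ swaps and leaves all other tokens in place.

**Tokens and votes.** The tokens are the demands, together with one *filler* for each vertex of $G$ that is not a site. That vertex is the filler's *home*. The fillers of a corridor's inner vertices are its *residents*.

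The configuration $\sigma_y$ puts each demand $c$ on $t_y(c)$ and each filler at home.

## 4. A satisfying labeling gives cheap transformations

**Lemma 5.** If $\operatorname{val}(\Phi)=1$, there is a configuration $\pi^*$ that can be turned into any $\sigma_y$ using at most $Z/2$ swaps between two demands and $O(Z/m)$ further swaps.

*Proof.* Let $\Lambda$ satisfy all edges. Let $\pi^*$ put each demand $c=(u,j)$ on $z_{\Lambda(u)}(c)$ and each filler at home. This is a configuration because each $\theta_a$ is a permutation.

Fix $y$. The demand $c$ will follow $P(c,\Lambda(u),y)$. First jump every demand to the first private vertex of its route. Then process the rounds of type $y$ in order. Between corridors, each demand waits on a private vertex of its route.

Consider a round $(h,i)$, and let $v$ be the common endpoint of the edges of $h$. By (2), the corridors used in this round are $(h,i,\Lambda(v),j')$ for $j'\in[N]$. Each is used by exactly one demand in each position.

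Fix one of these corridors, with inner vertices $w_1,\dots,w_\ell$ from left to right. Then $k$ demands wait on private vertices $A_1,\dots,A_k$ at its left junction. Another $k$ wait on $B_1,\dots,B_k$ at its right junction.

*Step 1.* For $p=1,\dots,k$, perform the jump $(A_p\,w_1)$, the swaps $(w_1\,w_2),\dots,(w_{\ell-1}\,w_\ell)$, and the jump $(w_\ell\,B_p)$.

This uses $2k$ jumps and $k(\ell-1)$ swaps between inner vertices. Fewer than $\ell^2=k$ of those swaps involve a resident. The others exchange two demands.

*Step 2.* The demand from $A_p$ is now on $B_p$. For $p\le k-\ell$, the demand from $B_p$ is on $A_{p+\ell}$. The remaining $\ell$ demands are on the inner vertices, and the residents are on $A_1,\dots,A_\ell$.

We want the demand from $B_p$ to be on $A_p$ for all $p$, with the residents at home. The total displacement to that configuration is at most $k\delta+2\ell(\ell+\delta)=O(k\delta)$. By (1), we reach it with $O(k\delta)$ swaps.

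*Step 3.* Each of the $2k$ demands is now adjacent to its exit junction. Jump it to the next private vertex of its route. The filler on that vertex moves to a private vertex that is not used again in any round.

After the last round, jump every demand to its terminal. At most $M(R+1)$ fillers are now away from home, each at distance at most $2\delta$. By (1), another $O(MR\delta)$ swaps give $\sigma_y$.

We processed $MR/(2k)$ corridors. The total is at most $k\ell\cdot MR/(2k)=Z/2$ swaps between demands, plus $O(MR\delta)=O(Z/m)$ further swaps. ∎

## 5. Tools for the lower bounds

### 5.1 Short walks follow routes

The *frame* $F_c\subseteq G_0$ of a demand $c$ is the union of its $qs$ routes.

**Lemma 6.** Let $c$ be good.

(a) The frame $F_c$ is a subdivision of $K_{q,s}$. Its branch vertices are the centers and terminals of $c$, and its subdivided edges are the routes.

(b) Let $P$ be a simple path of length at most $2L$ in $G_0$, with distinct ends in $F_c$ and no interior vertex in $F_c$. Then either $P$ is an edge of $F_c$, or $P$ joins the two ports of a corridor of $F_c$ and has length at least $R$.

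*Proof.* Call sites and corridors *hubs*. Form a bipartite multigraph $I$ on the demands and hubs. Join each demand to its $q$ centers, to its $s$ terminals, and to the corridors on each of its routes.

Every edge of $I$ carries a letter $\theta_a$, $\nu_y$ or $\rho_{\kappa,i}$. This letter maps the last coordinate of the demand to the last coordinate of the hub. By the choice of colors, the edges at any one node carry distinct letters.

A non-backtracking walk from $c=(u,j)$ back to $c$ therefore spells a nonempty reduced word that fixes $j$. Since $j$ is free, such a walk has length more than $2L+5$. Hence the nodes within distance $L+2$ of $c$ induce a tree $T$.

Map $G_0$ to $I$ by sending each site to itself, each port to its corridor, and each private vertex to its demand. Adjacent vertices go to equal or adjacent nodes.

Let $c'$ be any demand within distance $L+1$ of $c$. All its edges lie in $T$, so its hubs are distinct. Thus $F_{c'}$ is a subdivision of $K_{q,s}$ and an induced subgraph of $G_0$. Taking $c'=c$ proves (a). We also have:

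> (†) If a path whose image lies in $T$ leaves $F_{c'}$ and later returns, it first returns at the hub from which it left.

To see this, note that the private vertices of $c'$ have no neighbors outside $F_{c'}$. So the excursion maps to a walk in $T-c'$ between neighbors of $c'$. Distinct neighbors of $c'$ lie in distinct components of $T-c'$.

Now consider $P$. Its image lies within distance $L+1$ of $c$. If $P$ is a single edge, it belongs to $F_c$. Otherwise, by (†), its ends are the two ports of a corridor, and $P$ forms a cycle with that corridor.

This cycle contains a private vertex of some demand $c'$, together with both of its neighbors. By (†), each excursion of the cycle from $F_{c'}$ joins the two ports of a corridor of $F_{c'}$. Replace each excursion by that corridor. The result is a cycle in $F_{c'}$ that is no longer than the original. Every cycle in $F_{c'}$ contains at least four routes, so $P$ has length at least $R$. ∎

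A walk in $G$ *crosses* a corridor if it enters the inner vertices at one end and next leaves them at the other end. A walk *visits* a site or port if it meets the corresponding junction. Distance to a site or port likewise means distance to its junction.

**Lemma 7.** Let $c$ be good, let $x$ be a vertex of $G$, and let $\hat x$ be a vertex of $F_c$ nearest to $x$. Suppose a walk of length at most $L$ leads from $x$ to $t_y(c)$. Then there is a simple path in $F_c$ from $\hat x$ to $t_y(c)$ such that the walk crosses all but at most $R/m$ of the path's corridors, in the direction of the path.

*Proof.* Prepend a shortest path from $\hat x$ to $x$, and contract the junctions. The extended walk has length at most $2L$. List the vertices of $F_c$ that it visits, omitting consecutive repetitions.

Let $x',x''$ be consecutive in the list. Consider the piece of the walk between them that has no interior visit to a vertex of $F_c$. It contains a simple path from $x'$ to $x''$. That path uses none of the added bridges, so it is a subdivided path of $G_0$. By Lemma 6(b), $x'$ and $x''$ are adjacent in $F_c$.

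Suppose $x'x''$ is a corridor. If the piece starts by entering this corridor's inner vertices, it is a crossing. Otherwise it avoids those inner vertices altogether, and by Lemma 6(b) it has length at least $R$.

So the list is a walk in $F_c$ from $\hat x$ to $t_y(c)$. Only its first step can involve the prepended path. At most $1+L/R=1+m^4\le R/m$ of its corridor steps therefore fail to be crossings by the original walk. Erasing loops from the list gives the required simple path. ∎

### 5.2 Light traffic is expensive

Give demands weight 1 and fillers weight $W\ge1$. The *cost* of a swap is the sum of the two token weights. For $W=1$, the total cost is twice the number of swaps.

**Lemma 8.** Suppose a swap sequence starts and ends with the residents of a corridor at home, and that $\tau$ demands cross the corridor in the same direction. Then the swaps on the corridor's edges cost at least

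$$2(1+W)(1-4/m)\,\ell\,\min(\tau,m).$$

*Proof.* Say a resident *stays* if it never leaves the inner vertices. Suppose $n$ residents do not stay. The resident of $w_i$ needs at least $\min(i,\ell+1-i)$ moves to leave. So these $n$ residents make at least $n^2/4$ moves on the corridor's edges. If $n\ge4m^2$, the cost is at least $4Wm^4\ge2(1+W)\ell m$, and we are done.

Otherwise at least $\ell-4m^2=(1-4/m)\ell$ residents stay. Fix one of them, $x$, and say that the $\tau$ demands cross from left to right. Each must pass $x$, so at least $\tau$ swaps with demands move $x$ to the left.

Any two staying residents end in their original order. Their mutual swaps therefore contribute zero to the net displacement of either one. Since $x$ ends at home, at least $\tau$ swaps with tokens other than staying residents move $x$ to the right.

We have found $2\tau$ swaps for $x$, each costing at least $1+W$. Each involves exactly one staying resident, so no swap is counted twice. ∎

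### 5.3 Routes rarely meet without a good labeling

A *choice* is a map $\lambda$ from demands to $\Sigma$. Different demands $(u,j)$ with the same $u$ may receive different labels. For a corridor $K$ of type $y$, let $n_{K,p}(\lambda)$ count the demands $c$ for which $P(c,\lambda(c),y)$ uses $K$ in position $p$. Then

$$\sum_{K,p}n_{K,p}(\lambda)=sMR=2k|H|rN.\tag{3}$$

Pick a uniform $v\in V$, independent uniform edges $e=uv$ and $e'=u'v$ at $v$, and a uniform $j\in[N]$. Define

$$\operatorname{score}(\lambda)=\max_{\Lambda:U\to\Sigma}\ \Pr\bigl[f_e(\lambda(u,j))=f_{e'}(\Lambda(u'))\bigr].$$

The score is computable in polynomial time, because each $\Lambda(u')$ can be optimized separately. Labeling each $v$ by the random value $f_e(\lambda(u,j))$ shows that

$$\operatorname{score}(\lambda)\le\operatorname{val}(\Phi).\tag{4}$$

**Lemma 9.** If $\operatorname{score}(\lambda)\le\gamma$, then for every choice $\lambda'$,

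$$\sum_K\sum_{p\ne p'}n_{K,p}(\lambda)\,n_{K,p'}(\lambda')\le\frac{6sMR}{m},\qquad \sum_K\sum_p n_{K,p}(\lambda)^2\le3sMR.$$

*Proof.* Fix a test $h$ and pairs $(p,a)\ne(p',a')$. Put

$$X=\{j:\lambda(u(h,p),j)=a\},\qquad X'=\{j':\lambda'(u(h,p'),j')=a'\}.$$

Count the triples $(i,j,j')\in[r]\times X\times X'$ for which the two corresponding routes share a corridor in round $(h,i)$. By (2), there are none unless $f_{e_p}(a)=f_{e_{p'}}(a')$. The colors of $(h,p,a)$ and $(h,p',a')$ differ, so by (P1) the count is at most

$$rN\bigl(|X||X'|/N^2+\eta\bigr).\tag{5}$$

Let $p\ne p'$. Sum over $a,a'$ and average over $h$. The pair $(e_p,e_{p'})$ is distributed as $(e,e')$ conditioned on $e\ne e'$, an event of probability at least $1/2$. For each $j'$, the labeling $\lambda'(\cdot,j')$ is a candidate for $\Lambda$ in the definition of the score. The average count is therefore at most

$$rN\bigl(2\operatorname{score}(\lambda)+q^2\eta\bigr)\le3\gamma rN.$$

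Summing over $h,p,p'$ and using (3) gives at most $6k\gamma\,sMR=6sMR/m$.

For the second bound, take $\lambda'=\lambda$ and $p'=p$, and fix $h$. By (5), the pairs $a\ne a'$ contribute at most $rN(1+q^2\eta)\le2rN$. When $a=a'$, sharing a corridor forces $j=j'$, so these pairs contribute $rN$. Sum over $h,p$ and use (3). ∎

## 6. Proof of Theorems 1 and 2

Take $s=2$, $\alpha=\sigma_1$ and $\beta=\sigma_2$. For a good demand $c$, Lemma 6(a) describes all simple paths in $F_c$ from $t_1(c)$ to $t_2(c)$. Each consists of $P(c,a,1)$ reversed, followed by $P(c,a,2)$, for a single label $a$. It has $2R$ corridors.

**Displacement.** Following two routes shows that every demand is at distance at most $2R\ell+O(R\delta)\le L$ from its destination. For a good demand, apply Lemma 7 to a shortest path. This shows that the distance is at least $(2R-R/m)\ell$. Hence

$$D(\alpha,\beta)=2Z\,(1\pm O(1/m)).\tag{6}$$

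**The case $\operatorname{val}(\Phi)=1$.** Go from $\sigma_1$ to $\pi^*$ and then to $\sigma_2$, using Lemma 5. The cost is at most

$$2Z\,(1+O(1/m)).\tag{7}$$

**The case $\operatorname{val}(\Phi)\le\gamma$.** We show that every swap sequence from $\alpha$ to $\beta$ costs at least

$$4(1+W)Z\,(1-O(1/m)).\tag{8}$$

We may assume that its cost is at most $4(1+W)Z$. Then only $O(Z/L)=O(M/m)$ demands move more than $L$ times.

For each good demand $c$ that moves at most $L$ times, apply Lemma 7 to its trajectory. Let $\lambda(c)$ be the label of the resulting path. Define $\lambda$ arbitrarily on the other demands. By (4), Lemma 9 applies to $\lambda$.

Among the demands counted by $n_{K,p}(\lambda)$, let $\tau_{K,p}$ be the number that actually cross $K$ in the direction of their chosen path from $t_1$ to $t_2$. This direction depends only on $K$ and $p$. The $O(M/m)$ exceptional demands miss at most $2R$ corridors each, and the others miss at most $R/m$ each. So

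$$\sum_{K,p}\tau_{K,p}\ge2MR-O(MR/m).$$

Any nonnegative integers $\tau_p$ satisfy

$$\min\Bigl(\max_p\tau_p,\ m\Bigr)\ \ge\ \sum_p\tau_p-\sum_{p\ne p'}\tau_p\tau_{p'}-\frac1m\sum_p\tau_p^2.$$

This follows from $\min(\tau,m)\ge\tau-\tau^2/m$ and from $\sum_p\tau_p-\max_p\tau_p\le\sum_{p\ne p'}\tau_p\tau_{p'}$.

Apply this inequality to each corridor. Since $\tau_{K,p}\le n_{K,p}(\lambda)$, Lemma 9 with $\lambda'=\lambda$ gives

$$\sum_K\min\Bigl(\max_p\tau_{K,p},\ m\Bigr)\ge2MR-O(MR/m).$$

Distinct corridors have disjoint edge sets, so summing Lemma 8 over the corridors proves (8).

**Conclusion.** The ratio of (8) to (7) tends to $2+2W$ as $m\to\infty$. This proves Theorem 2.

For $W=1$, the two cases give $d\le Z(1+O(1/m))$ and $d\ge4Z(1-O(1/m))$. Together with (6), this proves Theorem 1. ∎

## 7. Proof of Theorem 3

Use the construction with votes $\sigma_1,\dots,\sigma_s$. From any configuration $\pi$ we decode a choice in polynomial time, as follows. For each demand $c$, take a vertex $\hat x_c$ of $F_c$ nearest to $\pi(c)$. Then take a route $P(c,\lambda(c),y_c)$ that contains $\hat x_c$. This defines $\lambda(c)$ and $y_c$.

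**Lemma 10.** If the decoded choice has $\operatorname{score}(\lambda)\le\gamma$, then

$$\sum_{y=1}^s\bar d(\pi,\sigma_y)\ge(s-1)Z-O(Z/m).$$

*Proof.* We may assume that every term is at most $sZ$. Fix $y$ and an optimal sequence of transpositions from $\pi$ to $\sigma_y$.

View each transposition as moving its two tokens in opposite directions along one shortest path. This gives every token a walk, and the walks have total length $2\bar d(\pi,\sigma_y)$.

Each edge is traversed equally often in its two directions, and these one-way counts sum to $\bar d(\pi,\sigma_y)$. For a corridor $K$, count the demands that cross it in each direction, and let $\chi_K$ be the larger count. Then

$$\bar d(\pi,\sigma_y)\ge\ell\sum_K\chi_K.\tag{9}$$

All but $O(M/m)$ demands are good and have walks of length at most $L$. Let $S_y$ consist of those among them with $y_c\ne y$. For $c\in S_y$, Lemma 7 gives a simple path in $F_c$ from $\hat x_c$ to $t_y(c)$.

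Since $y_c\ne y$, the vertex $\hat x_c$ is neither $t_y(c)$ nor interior to a route ending there. So the path ends with a whole route $P(c,\lambda'(c),y)$, which defines $\lambda'(c)$. Extend $\lambda'$ arbitrarily to all demands. Call $c\in S_y$ *faithful* if $\lambda'(c)=\lambda(c)$.

If $c$ is unfaithful, then $\hat x_c$ is neither the center $z_{\lambda'(c)}(c)$ nor interior to a route starting there. The path therefore reaches this center along a second whole route, whose type differs from $y$.

We record the crossings provided by Lemma 7 on the last route of each faithful demand, and on the last two routes of each unfaithful demand. Let $\xi_K$ and $\zeta_K$ be the numbers of faithful and unfaithful demands with a recorded crossing of $K$. Then

$$\sum_K\bigl(\xi_K+\tfrac12\zeta_K\bigr)\ge R\,|S_y|-MR/m.\tag{10}$$

Let $o_K$ count the ordered pairs $(c,c')$, with $c$ faithful, that have recorded crossings of $K$ in opposite directions. We claim that

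$$\chi_K\ge\xi_K+\tfrac12\zeta_K-o_K.\tag{11}$$

If $\xi_K=0$, this holds because at least half of the recorded demands go the same way. Otherwise, fix a faithful demand recorded at $K$. At most $o_K$ recorded demands go against it, so $\chi_K\ge\xi_K+\zeta_K-o_K$.

Only corridors of type $y$ can have $o_K>0$. On these, a pair counted by $o_K$ moves forward along $P(c,\lambda(c),y)$ and $P(c',\lambda'(c'),y)$. Opposite directions force different positions. Lemma 9 therefore gives $\sum_Ko_K=O(MR/m)$.

Combining this with (9), (10) and (11) gives

$$\bar d(\pi,\sigma_y)\ge R\ell\,|S_y|-O(Z/m).$$

Each demand has $y_c\ne y$ for exactly $s-1$ values of $y$. So $\sum_y|S_y|\ge(s-1)M-O(M/m)$, and summing over $y$ proves the lemma. ∎

Suppose an algorithm has ratio $2-2/s-\varepsilon$ under $\bar d$ or under $d$. Run it on the constructed votes, decode $\lambda$ from its output $\pi$, and accept if and only if $\operatorname{score}(\lambda)>\gamma$.

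If $\operatorname{val}(\Phi)\le\gamma$, we reject, by (4).

If $\operatorname{val}(\Phi)=1$, Lemma 5 bounds the optimum under either distance by $sZ/2+O(Z/m)$. Since $\bar d\le d$, in both cases

$$\sum_y\bar d(\pi,\sigma_y)\le(s-1)Z-\varepsilon sZ/2+O(Z/m).$$

For large $m$, Lemma 10 then forces $\operatorname{score}(\lambda)>\gamma$, so we accept. Hence P = NP.

Finally, suppose a randomized algorithm achieves this ratio in expectation. By Markov's inequality, it achieves ratio $2-2/s-\varepsilon/2$ with probability at least $\varepsilon/4$. Our test never accepts when $\operatorname{val}(\Phi)\le\gamma$, so repetition gives NP = RP. ∎

## 8. What remains open

These theorems determine the approximation thresholds when the graph or weight function is part of the input. The reduction needs alternative routes, so it does not apply to trees. There, token swapping is NP-hard [16] and the best known ratio is 2. Nor does it apply to weighted paths, which give the weighted Kendall distance of [1].
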